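\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coroalph}[theoalph]{Corollary}
\theoremstyle{remark}
\newtheorem{ques}[prop]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Asymptotic expansion of smooth maps in arbitrary dimension}
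\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $C^\infty$ maps of a closed manifold of any dimension, with no assumption on the critical set.
We characterize the expanding absolutely continuous invariant measures that come from a Young tower with an exponential tail.
It follows that an ergodic expanding absolutely continuous measure is exponentially mixing, up to a period, when the periodic orbits expand at a uniform average rate.
This proves in every dimension a version of the sufficiency part of a conjecture of Luzzatto.

We also prove that exponential shrinking of components, a condition that involves neither derivatives nor measures, yields finitely many absolutely continuous invariant measures, exponentially mixing up to a period, whose basins cover almost every point.
Finally, for $C^\infty$ maps we remove the non-degeneracy and slow recurrence hypotheses from the theorems of Alves, Luzzatto and Pinheiro, and of Gou\"ezel, on decay of correlations.
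\end{abstract}

\maketitle

\section{Introduction}
For maps of the interval, it is well understood when there is an exponentially mixing absolutely continuous invariant probability (acip).
A topologically exact smooth map with non-flat critical points has one exactly when the Lyapunov exponents of its repelling periodic orbits stay away from zero, and exactly when the preimages of small intervals shrink exponentially.
This is due to Nowicki and Sands~\cite{NS98} for one critical point and to Rivera-Letelier~\cite{RL12} in general; see~\cite{PRL07,PRS03} for rational maps.

In higher dimension, the general theorems on mixing rates~\cite{ALP05,Gou06} are of another kind.
They require a non-degenerate critical set, and they take as input two estimates on Lebesgue typical orbits: one for the expansion, and one for the recurrence to the critical set.

Here we give criteria of the one-dimensional kind, in terms of periodic orbits and of shrinking of preimages, for $C^\infty$ maps in every dimension.
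The critical set is arbitrary.
The proofs rest on an estimate that holds for every smooth map: along all but exponentially few orbits, the derivative describes the nonlinear dynamics up to a small exponential error.

\subsection{Exponential tails}
\label{ss:main}
Throughout, $M$ is a closed Riemannian manifold of dimension~$d \ge 1$, its volume is~$\Leb$, and \emph{smooth} means~$C^\infty$.
For a linear map~$A$ put $\co(A) := \min_{|v| = 1} |Av|$.
For a smooth map $F \colon M \to M$ and an invariant probability~$\nu$, put $JF := |\det DF|$ and
$$ S_n(F, x) := \sum_{j = 0}^{n - 1} \ln \co(DF(F^j(x))), $$
$$ \chi_\nu(F) := \int \ln \co(DF) \dd\nu,
\qquad
P_\nu(F) := h_\nu(F) - \int \ln JF \dd\nu. $$
An ergodic measure~$\mu$ of~$f$ is \emph{expanding} if its smallest Lyapunov exponent, which is $\lim_N \chi_\mu(f^N)/N$, is positive.
A compact forward invariant set is \emph{uniformly expanding} if $\co(Df^n) > 1$ on it for some~$n$.
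For an acip~$\mu$, let~$\Omega(\mu)$ be the open set of points near which the density of~$\mu$ is bounded away from zero.

The correlations of~$(f, \mu)$ \emph{decay at rate~$a_n$} if there is~$C$ such that for all bounded measurable~$\varphi$, all Lipschitz~$\psi$ and all~$n \ge 1$,
$$ \left| \int \varphi \circ f^n \cdot \psi \dd\mu - \int \varphi \dd\mu \int \psi \dd\mu \right|
\le C \sup|\varphi| \, \Lip(\psi) \, a_n. $$
They decay at this rate \emph{up to a period} if $\mu = \frac1q \sum_{j < q} f^j_* \mu'$ for some~$q$ and some $f^q$-invariant~$\mu'$ such that those of~$(f^q, \mu')$ do.
If~$\mu$ is mixing, then $\mu' = \mu$.
Young towers are recalled in~\S\ref{ss:towers}.

\begin{maintheo}
Let $f \colon M \to M$ be a smooth map and~$\mu$ an ergodic expanding acip.
The following conditions are equivalent.
\begin{enumerate}
\item[1.] The measure~$\mu$ is given by a Young tower with an exponential tail.
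\item[2.] There are $N \ge 1$ and $c > 0$ such that $\mu\{ x : S_n(f^N, x) \le cn \} = O(e^{-cn})$.
\item[3.] There are $N \ge 1$ and $c > 0$ such that every ergodic measure~$\nu$ of~$f^N$ with uniformly expanding support and with $\nu(\Omega(\mu)) > 0$ satisfies
$$ \chi_\nu(f^N) \ge c \quad\text{or}\quad P_\nu(f^N) \le -c. $$
\end{enumerate}
When they hold, $\mu$ is exponentially mixing up to a period, and its density belongs to~$L^p(\Leb)$ for some $p > 1$.
\end{maintheo}

Condition~1 also gives the central limit theorem and the almost sure invariance principle~\cite{MN05,You99}.
The main implication is $3 \Rightarrow 1$.
Its hypothesis only involves invariant sets that avoid the critical points.

\subsection{Periodic orbits}
For a periodic point~$p$ of~$F$, write~$\chi_p(F)$ for the value of~$\chi_\nu(F)$ at the invariant measure on its orbit.

\begin{coroalph}
\label{c:periodic}
Let~$f$ be a smooth map and~$\mu$ an ergodic expanding acip.
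Suppose that for some $N \ge 1$,
\begin{equation}
\label{e:UHP}
\inf \{ \chi_p(f^N) : p \text{ repelling periodic point in } \Omega(\mu) \} > 0.
\end{equation}
Then the conditions of the Main Theorem hold, so~$\mu$ is exponentially mixing up to a period.
Conversely, if $d = 1$ and~$\mu$ is exponentially mixing, then~\eqref{e:UHP} holds.
\end{coroalph}

Luzzatto~\cite{Luz06} calls~$f$ nonuniformly expanding if $\liminf_n S_n(f, x)/n$ exceeds a positive constant almost everywhere.
He conjectured that such a map has exponential decay of correlations if and only if the Lyapunov exponents of its invariant measures are uniformly positive~\cite[Conjecture~1]{Luz06}.
Corollary~\ref{c:periodic} proves the ``if'' part in every dimension, when the expansion of an invariant measure is computed with the averages that define nonuniform expansion.
In~\S\ref{ss:notes} we compare this with the formulation by Oseledets exponents, and we note that the ``only if'' part fails already for $d = 2$.

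\subsection{Shrinking of components}
A continuous map~$f$ satisfies the \emph{Exponential Shrinking of Components} condition if there are $\delta_0, C, \chi > 0$ such that for every $n \ge 0$ and every connected set~$W$,
\begin{equation}
\label{e:ESC}
\diam f^n(W) \le \delta_0 \quad\Longrightarrow\quad \diam W \le C e^{-\chi n}.
\end{equation}
The next result does not presuppose an acip.

\begin{theoalph}
\label{t:ESC}
Let $f \colon M \to M$ be a smooth map satisfying the Exponential Shrinking of Components condition.
Then~$f$ has finitely many ergodic acips, their basins cover almost all of~$M$, and each is given by a Young tower with an exponential tail.
If~$f$ is also topologically exact, then its acip is unique and exponentially mixing.
\end{theoalph}

Condition~\eqref{e:ESC} passes from~$g$ to $h \circ g \circ h^{-1}$ whenever~$h$ is a H\"older continuous homeomorphism.
So Theorem~\ref{t:ESC} applies to every smooth map that is H\"older conjugate to an expanding map, or to any other map satisfying~\eqref{e:ESC}, whatever its critical points are.
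For rational maps and for interval maps with non-flat critical points, the corresponding result is in~\cite{PRL07}; see also~\cite[Corollary~A]{RL12}.
That proof depends on the Koebe principle and on the finiteness of the critical set.

\subsection{Mixing rates without slow recurrence}
Theorem~\ref{t:ESC} is deduced from the following result.

\begin{theoalph}
\label{t:rates}
Let $f \colon M \to M$ be smooth.
Suppose that for some $N \ge 1$ and $c > 0$, the measure $\Leb\{ x : S_n(f^N, x) \le cn \}$ is
$$ O(n^{-\beta}) \text{ with } \beta > 1,
\quad\text{or}\quad
O(e^{-\gamma n^\alpha}) \text{ with } \gamma > 0 \text{ and } 0 < \alpha \le 1. $$
Then almost every point is in the basin of one of finitely many ergodic acips, each given by a Young tower whose tail has a bound of the same form, possibly with a smaller~$\gamma$.
Up to a period, their correlations decay at rate~$n^{1 - \beta}$ in the first case, and at rate~$e^{-\gamma' n^\alpha}$ for some $\gamma' > 0$ in the second.
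\end{theoalph}

These rates are obtained in~\cite{ALP05,Gou06} for~$C^2$ maps, under two more assumptions, which go back to~\cite{ABV00}: the map behaves like a power of the distance to its critical set, and the time needed for slow recurrence to that set has an equally small tail.

\subsection{Notes and references}
\label{ss:notes}
Suppose there is~$C$ such that, for all $x$, $n$ and~$k$,
$$ \co(Df^{n + k}(x)) \le C \, \co(Df^k(f^n(x))) \, \co(Df^n(x)). $$
Then $\chi_p(f^N)/N$ is within $(\ln C)/N$ of the smallest Lyapunov exponent of~$p$.
So~\eqref{e:UHP} says precisely that these exponents stay away from zero.
This covers dimension~$1$, conformal maps, and skew products with one-dimensional fibers dominated by the base.
In general $\chi_p(f^N)/N$ is only a lower bound for the smallest exponent, and we do not settle the following form of Luzzatto's conjecture.

\begin{ques}
For $d \ge 2$, does Corollary~\ref{c:periodic} hold with the smallest Lyapunov exponent of~$p$ in place of~$\chi_p(f^N)$?
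\end{ques}

Unlike the result of~\cite{RL12}, Corollary~\ref{c:periodic} assumes that an expanding acip exists.
This is no restriction in the setting of the conjecture, by Propositions~\ref{p:good} and~\ref{p:inducing}.

To see that~\eqref{e:UHP} is not necessary when $d = 2$, consider the map of~$\R^2/\mathbb{Z}^2$ given by
$$ f(x, y) = \left( 4x, \; 2y - \tfrac{1}{2\pi} \cos^2(\pi x) \sin(2\pi y) \right). $$
It is a topologically exact local diffeomorphism, and its fixed point~$(0, 0)$ has a zero exponent.
In the metric $K^2 \mathrm{d}x^2 + \mathrm{d}y^2$ we have $\co(Df) \ge 2 - \cos^2(\pi x) - 1/K$.
For large~$K$, Theorem~\ref{t:rates} and large deviations for $x \mapsto 4x$ show that~$f$ has an exponentially mixing acip of full support.
Examples of this type go back to~\cite{ABV00}.

Yomdin's theory was used to construct SRB measures by Burguet~\cite{Bur24} on surfaces, by Delplanque~\cite{Del24} in dimension~$1$, and by Ben Ovadia and Burguet~\cite{BOB25} for diffeomorphisms in any dimension.
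The last paper is the closest to ours in method.
The idea of following a tree of Yomdin charts, and finding times of bounded geometry in it by counting, comes from~\cite{BOB25,Bur24}.
Our Proposition~\ref{p:charts} differs in that it needs no expansion, which is essential for Theorem~\ref{t:ESC}, and in that it controls distortion near critical points.
The good times of~\S\ref{s:good} are a variant of the hyperbolic times of~\cite{ABV00} and the zooming times of~\cite{Pin11}.
The nice sets of~\S\ref{s:inducing} are built as in~\cite{Pin11,PRL07}, and Proposition~\ref{p:inducing}(3) plays the role of the tail estimate in~\cite{Gou06}.
Condition~3 is in the spirit of strong positive recurrence~\cite{BCS25}; see~\cite{DL26} for measures of maximal entropy of maps with critical points.

\subsection{Strategy and organization}
After the preliminaries of~\S\ref{s:preliminaries}, we attach in~\S\ref{s:charts} a nested sequence of charts to a typical orbit.
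A chart can be much thinner than the derivative requires, and we call the logarithm of this defect its loss.
Quantitative Sard estimates bound the number of charts by a Jacobian.
A comparison of volumes then shows that the average loss is small, outside a set of exponentially small measure.

In~\S\ref{s:good} we deduce that a typical expanding orbit has many times at which a ball of fixed size pulls back with bounded distortion.
In~\S\ref{s:inducing} we build towers from these times.
The Main Theorem and Corollary~\ref{c:periodic} are proved in~\S\ref{s:main}: an orbit that lags behind is followed until it catches up, and the resulting orbit segments are closed into a uniformly expanding set with a small exponent.
Theorems~\ref{t:ESC} and~\ref{t:rates} are proved in~\S\ref{s:shrinking}.

\section{Preliminaries}
\label{s:preliminaries}
We fix an isometric embedding of~$M$ in some~$\R^D$.
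The singular values of a linear map~$A$ on a $d$-dimensional space are $s_1(A) \ge \dots \ge s_d(A) = \co(A)$.
Recall that $\co(AB) \ge \co(A)\co(B)$.
The letter~$C$ stands for constants that may change from line to line.

\subsection{Young towers}
\label{ss:towers}
A \emph{Young tower} for~$f$ consists of a nonempty open set~$V$, a countable family of disjoint open sets~$W \subset V$ covering almost all of~$V$, and an integrable function~$R$ on~$V$ that equals a positive integer on each~$W$, with the following properties.
The map $T := f^R$ sends each~$W$ diffeomorphically onto~$V$, and there are $\lambda, C_0 > 1$ such that for $x, y \in W$ and $0 \le j \le R$,
$$ \lambda \dist(x, y) \le \dist(Tx, Ty),
\qquad
\dist(f^j(x), f^j(y)) \le C_0 \dist(Tx, Ty), $$
$$ |\ln JT(x) - \ln JT(y)| \le C_0 \dist(Tx, Ty). $$
The \emph{tail} is the sequence $\Leb\{R > n\}$.
A tower for an iterate of~$f$ is also a tower for~$f$.

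\begin{fact}[\cite{You99}, and \cite{Gou06} for $\alpha < 1$]
\label{f:Young}
The map~$T$ has an ergodic invariant probability~$\nu_T$ whose density on~$V$ is bounded away from~$0$ and~$\infty$.
The normalization~$\mu$ of $\sum_{j \ge 0} f^j_*(\nu_T|_{\{R > j\}})$ is an ergodic acip of~$f$.
If the tail is $O(n^{-\beta})$ with $\beta > 1$, or $O(e^{-\gamma n^\alpha})$ with $0 < \alpha \le 1$, then the correlations of~$\mu$ decay up to a period at rate~$n^{1 - \beta}$, or~$e^{-\gamma' n^\alpha}$ for some $\gamma' > 0$, respectively.
Here~$q$ is the greatest common divisor of the values of~$R$, and~$\mu'$ is the measure of the same tower viewed as a tower for~$f^q$.
\end{fact}

We say that~$\mu$ is \emph{given by} the tower.
It is expanding, and $\Leb|_V \le C\mu$.

\begin{lemm}
\label{l:tower}
Let~$\mu$ be given by a Young tower.
If the tail is exponential, then the density of~$\mu$ is in~$L^p(\Leb)$ for some $p > 1$.
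If~$f$ is topologically exact, then $\mu' = \mu$ and the basin of~$\mu$ has full Lebesgue measure.
\end{lemm}
\begin{proof}
Let $\Lambda \ge 1$ bound~$\|Df\|$.
If $R = n$ on~$W$ and $j < n$, then $f^j_*(\Leb|_W)$ has density at most $\Lambda^{dn} \sup_W (1/JT) \le C \Lambda^{dn} \Leb(W)$.
So the part of the density of~$\mu$ that comes from $\{R = n\}$ is bounded by~$Cn\Lambda^{dn}$, and its integral is exponentially small.
The~$L^p$ norms of these parts are summable for~$p$ close to~$1$.

If~$f$ is topologically exact, then $f^{qn}(V) = M$ for some~$n$.
Lipschitz maps send null sets to null sets, so the basin of~$\mu'$ for~$f^q$ has full measure.
The ergodic acip~$f_*\mu'$ of~$f^q$ must then equal~$\mu'$.
\end{proof}

\subsection{Two results of Yomdin}
Put $Q := [-1, 1]^d$ and $Q' := [-\frac12, \frac12]^d$.
For a~$C^r$ map~$\phi$ on~$Q$, put $\|\phi\|_r := \max_{1 \le i \le r} \sup_Q \|D^i\phi\|$.
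In the next two statements, $C$ depends only on $r$, $d$ and~$D'$.

\begin{fact}[Reparametrization lemma \cite{Gro87,Yom87}; see also \cite{Bur08}]
\label{f:reparametrization}
Let $H \colon Q \to \R^{D'}$ satisfy $\|H\|_r \le L$, with $L \ge 1$, and let~$B$ be a ball of radius~$1$.
Then~$H^{-1}(B)$ is covered by the images of at most~$C L^{d/r}$ maps $\sigma \colon Q \to Q$ of class~$C^r$ with $\|\sigma\|_r \le 1$ and $\|H \circ \sigma\|_r \le 1$.
\end{fact}

\begin{fact}[Quantitative Sard theorem \cite{Yom83}, {\cite[Chapter~7]{YC04}}]
\label{f:Sard}
Let $P \colon \R^d \to \R^{D'}$ be a polynomial map of degree at most~$r$, and let $\lambda_1 \ge \dots \ge \lambda_d \ge 1$.
Then the image by~$P$ of $\{ t \in Q : s_i(DP(t)) \le \lambda_i \text{ for all } i \}$ is covered by at most $C \lambda_1 \cdots \lambda_d$ balls of radius~$1$.
\end{fact}

\subsection{Selecting times}
Given $a > 0$ and nonnegative numbers $e_0, \dots, e_n$, call an index~$k$ \emph{$a$-calm} if $e_j + \dots + e_k \le a(k - j + 1)$ for all $j \le k$.
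Part~2 below is Pliss' lemma.

\begin{lemm}
\label{l:Pliss}
\begin{enumerate}
\item[1.] At most $(e_0 + \dots + e_n)/a$ indices are not $a$-calm.
\item[2.] If $b > 0$, $x_1, \dots, x_n \le B$ and $x_1 + \dots + x_n \ge 2bn$, then at least~$bn/B$ indices $k \ge 1$ satisfy $x_{j + 1} + \dots + x_k \ge b(k - j)$ for all $0 \le j < k$.
\end{enumerate}
\end{lemm}
\begin{proof}
For part~1, take the largest~$k$ that is not calm and an interval~$[j, k]$ that witnesses it, and repeat below~$j$.
This covers the indices that are not calm by disjoint intervals on which the average exceeds~$a$.
For part~2, the running maximum of $\sum_{i \le k} (x_i - b)$ goes from~$0$ to at least~$bn$ in steps of size at most~$B$.
Every~$k$ at which it increases has the stated property.
\end{proof}

\begin{lemm}
\label{l:regrouping}
Let~$F$ be smooth with $\|DF\| \le \Lambda$, where $\Lambda \ge 1$, and let $x \in M$ and $n, L \ge 1$.
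Let $0 = r_0 < \dots < r_k$ be integers with $r_{k - 1} < nL \le r_k$.
Put $\ell_i := r_i - r_{i - 1}$ and $m_i := \co(DF^{\ell_i}(F^{r_{i - 1}}(x)))$, and suppose $m_i \ge \Lambda^{-\ell_i}$ for all~$i$.
Then for every $\ell \ge 1$,
$$ S_n(F^L, x) \ge \sum_{i = 1}^k \ln m_i - 2d \ln\Lambda \cdot \Big( n\ell + \sum_{i : \ell_i > \ell} \ell_i \Big). $$
\end{lemm}
\begin{proof}
Cut~$[0, nL]$ at the multiples of~$L$ and at the~$r_i$.
Then $S_n(F^L, x)$ is at least the sum over the pieces of the value of~$\ln \co$ at the corresponding derivative.
An interval $[r_{i - 1}, r_i]$ having none of $L, 2L, \dots, nL$ in its interior is a piece, and contributes~$\ln m_i$.

At most~$n$ intervals remain, so their total length is at most $n\ell + \sum_{\ell_i > \ell} \ell_i$.
Along such an interval the Jacobian is at least $m_i^d \ge m_i \Lambda^{-d\ell_i}$.
On a piece of length~$s$ the Jacobian is at most~$\Lambda^{ds}$ times~$\co$, and on a part of length~$s$ beyond~$nL$ it is at most~$\Lambda^{ds}$.
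So the interval contributes at least $\ln m_i - 2d\ell_i \ln\Lambda$.
\end{proof}

\section{Charts along typical orbits}
\label{s:charts}
This section is devoted to the estimate on which the rest of the paper depends.
A \emph{chart} is just a map from~$Q$ to~$M$; it need not be injective.

\begin{prop}
\label{p:charts}
For every $\eps > 0$ there is~$A > 0$, depending only on~$\eps$ and~$M$, with the following property.
Let $F \colon M \to M$ be smooth with $\|DF\| \le \Lambda$, where $\Lambda \ge 2$.
Let $u_1, u_2 \colon M \to [0, 1]$ be smooth, put $u := u_1 u_2$, and let $\delta > 0$ be sufficiently small.
Then there is~$C$ such that for every $n \ge 1$, outside a set of measure at most~$Ce^{-n}$, the following holds for each~$x$ with $u(F^j(x)) > 0$ for all $j < n$.
There are charts $\phi_0, \dots, \phi_n$, maps $\tau_1, \dots, \tau_n \colon Q \to Q$, points $t_0, \dots, t_n \in Q'$ and numbers $e_0, \dots, e_n \ge 0$ such that:
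\begin{enumerate}
\item[1.] We have $\|\phi_j\|_2 \le \delta$ and $\phi_j(t_j) = F^j(x)$.
For $j \ge 1$,
$$ \phi_j = F \circ \phi_{j - 1} \circ \tau_j,
\qquad \tau_j(t_j) = t_{j - 1},
\qquad \|\tau_j\|_2 \le \tfrac12, $$
and $\ln (u_l \circ \phi_{j - 1} \circ \tau_j)$ is finite and $1$-Lipschitz on~$Q$ for $l = 1, 2$.
\item[2.] For $j \le k$ put $\phi_{j, k} := \phi_j \circ \tau_{j + 1} \circ \dots \circ \tau_k$.
For all $k \le n$ and $v \in \R^d$,
\begin{equation}
\label{e:size}
\delta |v| \le \sum_{j = 0}^k \exp(e_j + \dots + e_k) \, |D\phi_{j, k}(t_k) v|.
\end{equation}
\item[3.] We have
\begin{equation}
\label{e:loss}
\sum_{j = 0}^n e_j \le (A + \eps \ln\Lambda) n + \eps \sum_{j = 0}^{n - 1} \ln \frac{1}{u(F^j(x))}.
\end{equation}
\end{enumerate}
\end{prop}

Item~1 implies $F \circ \phi_{j, k} = \phi_{j + 1, k}$ for $j < k$, and $\|\phi_{j, k}\|_2 \le \delta$.
Thus the vectors in~\eqref{e:size} are the successive images of one tangent vector at~$x$.
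The inequality says that in each direction some iterate of the chart has size about~$\delta$, up to the losses~$e_j$.
It is important that~$A$ does not depend on~$F$, since~$F$ will be a high iterate of~$f$.

We first treat a single step.
Put $s := 1/(2d)$ and $\eta := s\eps$, and fix $r \ge 2$ with $2d/(r - 1) \le \eta/2$.
Call~$\phi$ a \emph{$\delta$-chart} if $\|\phi\|_r \le \delta$.
Extend $F$, $u_1$ and~$u_2$ to a neighborhood of~$M$ by means of the nearest point projection.
For a $\delta$-chart~$\phi$, the derivative $D^i(F \circ \phi)$ is $DF \cdot D^i\phi + O(\delta^2)$.
So if~$\delta$ is small, every $\delta$-chart satisfies
$$ \|F \circ \phi\|_r \le 2\Lambda\delta
\quad\text{and}\quad
\|u_l \circ \phi\|_r \le 1. $$

\begin{lemm}
\label{l:step}
There is~$A_0 \ge 1$, depending only on $\eps$, $d$ and~$D$, such that for each $\delta$-chart~$\phi$ there is a countable family of pairs~$(\tau, E)$, with $\tau \colon Q \to Q$ of class~$C^r$ and with~$E \subset Q'$ a Borel set on which $J\tau > 0$, having the following properties.
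\begin{enumerate}
\item[1.] We have $\|\tau\|_r \le \frac12$, the map $F \circ \phi \circ \tau$ is a $\delta$-chart, and $\ln(u_l \circ \phi \circ \tau)$ is finite and $1$-Lipschitz for $l = 1, 2$.
\item[2.] The sets~$\tau(E)$ cover almost all of $\{ u \circ \phi > 0 \}$.
\item[3.] The \emph{loss} $e_\tau(t) := -\ln \co\big( D(\tau, \, \delta^{-1} F \circ \phi \circ \tau)(t) \big)$ is nonnegative, and
$$ \sum_{(\tau, E)} \; \sup_{t \in E} \; u(\phi(\tau(t)))^{\eta} \, \exp(s e_\tau(t)) \, J\tau(t) \le A_0 \Lambda^\eta. $$
\end{enumerate}
\end{lemm}
\begin{proof}
In this proof~$C$ depends only on $\eps$, $d$ and~$D$.
Put $G := \delta^{-1} F \circ \phi$, so that $\|G\|_r \le 2\Lambda$.
For integers $a_1 \ge \dots \ge a_d \ge 0$ and $b_1, b_2 \ge 0$, let~$Z_{a, b}$ be the set of~$t \in Q$ such that for all~$i$ and~$l$,
$$ 2^{a_i} \le \max\{1, s_i(DG(t))\} < 2^{a_i + 1}
\quad\text{and}\quad
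\tfrac12 < 2^{b_l} u_l(\phi(t)) \le 1. $$
These sets partition $\{u \circ \phi > 0\}$, and at most $(2 + \log_2\Lambda)^d$ values of~$a$ occur.
Write $|a| := \sum a_i$ and $|b| := b_1 + b_2$.

\partn{1}
We show that $G(Z_{a, b})$ is covered by $C \Lambda^{d/(r - 1)} 2^{|a|}$ unit balls.
Cut~$Q$ into at most $C\Lambda^{d/(r - 1)}$ cubes of diameter at most $(2\Lambda)^{-1/(r - 1)}$.
On each of them, the Taylor polynomial~$P$ of~$G$ of degree~$r - 1$ at the center satisfies $|G - P| \le 1$ and $\|DG - DP\| \le 1$.
Hence $s_i(DP) \le 2^{a_i + 2}$ on the part of~$Z_{a, b}$ in this cube, and the assertion follows from Fact~\ref{f:Sard}.

\partn{2}
The map $H := (G, \, 2^{b_1} u_1 \circ \phi, \, 2^{b_2} u_2 \circ \phi)$ satisfies $\|H\|_r \le 4\Lambda 2^{|b|}$.
By part~1, the set $H(Z_{a, b})$ is covered by $C \Lambda^{d/(r - 1)} 2^{|a|}$ unit balls.
By Fact~\ref{f:reparametrization} and the choice of~$r$, the set~$Z_{a, b}$ is covered by the images of at most
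\begin{equation}
\label{e:count}
C \Lambda^{\eta/2} \, 2^{|a|} \, 2^{\eta|b|/2}
\end{equation}
maps $\sigma \colon Q \to Q$ with $\|\sigma\|_r \le 1$ and $\|H \circ \sigma\|_r \le 1$.

Take a Whitney family of homotheties $\omega \colon Q \to Q$: their ratios have the form $2^{-k} \le 1/(16\sqrt d)$, at most $C 2^{k(d - 1)}$ of them have ratio~$2^{-k}$, and the sets~$\omega(Q')$ cover the interior of~$Q$.
For each choice of $a$, $b$, $\sigma$ and~$\omega$ put
$$ \tau := \sigma \circ \omega,
\qquad
E := \{ t \in Q' : \tau(t) \in Z_{a, b} \text{ and } J\tau(t) > 0 \}, $$
and keep the pair if~$E$ is nonempty.
Item~2 holds because $\sigma(\partial Q)$ and the set of critical values of~$\sigma$ are null.
If~$\omega$ has ratio~$2^{-k}$, then $\|\tau\|_r$ and $\|H \circ \tau\|_r$ are at most~$2^{-k}$.
In particular $2^{b_l} u_l \circ \phi \circ \tau$, which exceeds~$\frac12$ on~$E$, is at least~$\frac38$ on~$Q$ and has gradient at most~$\frac1{16}$.
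This gives item~1.

\partn{3}
For $t \in E$, put $\Xi := D(\tau, G \circ \tau)(t)$ and $\Theta := s_1(\Xi) \cdots s_d(\Xi)$.
Since $\|\Xi\| \le 2^{1 - k} \le 1$, we have $\Theta \le \exp(-e_\tau(t)) \le 1$ and $\Theta \le 2^{(1 - k)d}$.
On the other hand,
$$ \Theta = J\tau(t) \prod_{i = 1}^d \big( 1 + s_i(DG(\tau(t)))^2 \big)^{1/2} \ge 2^{|a|} J\tau(t). $$
Therefore
$$ u(\phi(\tau(t)))^\eta \exp(s e_\tau(t)) J\tau(t)
\le 2^{-\eta|b| - |a|} \Theta^{1 - s}
\le C \, 2^{-\eta|b| - |a|} \, 2^{-k(d - 1/2)}. $$
The sum over~$\omega$ is at most $C 2^{-\eta|b| - |a|}$.
By~\eqref{e:count}, the sum over~$\sigma$ and~$\omega$ is at most $C\Lambda^{\eta/2} 2^{-\eta|b|/2}$.
Summing over~$b$ and~$a$ gives at most $C \Lambda^{\eta/2} (2 + \log_2\Lambda)^d$, which proves item~3.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:charts}]
Choose finitely many charts of the form $\phi_0(t) = \exp_z(\delta t/2)$ such that the sets~$\phi_0(Q')$ cover~$M$.
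For small~$\delta$ they are $\delta$-charts, and $\co(D\phi_0) \ge \delta/4$.
Put $E_0 := Q'$ and $e_0 := \ln 4$.
For each $\delta$-chart, fix a family as in Lemma~\ref{l:step}.

A \emph{path} of length~$n$ consists of one of the charts~$\phi_0$ and pairs $(\tau_j, E_j)$, for $1 \le j \le n$, where $(\tau_j, E_j)$ is in the family of~$\phi_{j - 1}$ and $\phi_j := F \circ \phi_{j - 1} \circ \tau_j$.
A \emph{code} of~$x$ is a path together with points $t_j \in E_j$ such that $\tau_j(t_j) = t_{j - 1}$ and $\phi_0(t_0) = x$.
There are countably many paths, and the maps~$\phi_{0, j}$ are Lipschitz.
So by Lemma~\ref{l:step}(2) and induction, almost every~$x$ with $u(F^j(x)) > 0$ for all $j < n$ has a code of length~$n$.

Given a code, put $e_j := e_{\tau_j}(t_j)$ for $j \ge 1$.
Item~1 is clear.
By the definition of the loss,
$$ \delta|v| \le \exp(e_k) \big( \delta |D\tau_k(t_k) v| + |D\phi_k(t_k) v| \big), $$
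and~\eqref{e:size} follows by induction on~$k$.

For a fixed path, a code is determined by~$t_n$, and it is a code of $x = \phi_{0, n}(t_n)$.
Put $w(t_n) := \prod_{j = 1}^n u(F^{j - 1}(x))^\eta \exp(s e_j)$.
Since $J\phi_{0, n}(t_n) \le \delta^d \prod_j J\tau_j(t_j)$, applying Lemma~\ref{l:step}(3) $n$~times gives
$$ \sum_{\text{paths}} \int w \, J\phi_{0, n} \dd t_n \le C (A_0 \Lambda^\eta)^n, $$
where each integral is over those~$t_n$ that define a code.
By Markov's inequality and the area formula, the points having a code with $w \ge (e A_0 \Lambda^\eta)^n$ form a set of measure at most~$Ce^{-n}$.
For every other code, taking logarithms gives~\eqref{e:loss} with $A := \ln 4 + 2d(1 + \ln A_0)$.
\end{proof}

\section{Good times}
\label{s:good}
In this section we pass from expansion of the derivative to inverse branches defined on balls of a fixed size.

Let~$F$ be smooth with $\|DF\| \le \Lambda$.
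Writing $s_i = s_i(DF)$, put
$$ u_1 := \Lambda^{-2d} \prod_i s_i^2,
\qquad
u_2 := d^{-1} \Lambda^{-2(d - 1)} \sum_i \prod_{j \ne i} s_j^2. $$
Up to constant factors, these are coefficients of the characteristic polynomial of $DF^* DF$, so they are smooth.
They satisfy
\begin{equation}
\label{e:u}
\left( \frac{\co(DF)}{\Lambda} \right)^{2d} \le u_l \le 1
\quad\text{and, where } JF > 0, \quad
\co(DF)^2 \le \Lambda^2 \frac{u_1}{u_2} \le d \, \co(DF)^2.
\end{equation}

Let $K > 0$, and let $\rho > 0$ be such that balls of radius at most~$\rho$ are convex.
A \emph{good branch of order $n \ge 1$} on an open set~$U$ is a smooth map $g \colon U \to M$ with $F^n \circ g = \mathrm{id}$, such that for $1 \le i \le n$ and $l = 1, 2$, the map $g_i := F^{n - i} \circ g$ satisfies
$$ \|Dg_i\| \le 10^{-i}
\quad\text{and}\quad
\|D \ln(u_l \circ g_i)\| \le K 2^{-i}. $$
We call~$n$ a \emph{good time} of~$x$ if some good branch of order~$n$ on $B(F^n(x), \rho)$ sends~$F^n(x)$ to~$x$.
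This is a closed condition on~$x$.
Let~$\cN_n(x)$ be the number of good times of~$x$ in~$[1, n]$.
The following properties come directly from the definition and~\eqref{e:u}.
\begin{enumerate}
\item[(G1)] Each~$g_i$ is a good branch, and so is a composition of good branches.
\item[(G2)] A good branch is a diffeomorphism onto an open set.
Two good branches of the same order on a connected set are equal or have disjoint images.
\item[(G3)] On a ball of radius at most~$\rho$, a good branch~$g$ of order~$n$ is $10^{-n}$-Lipschitz, $\ln Jg$ is $K$-Lipschitz, and the oscillation of $S_n(F, g(\cdot))$ is at most $2K\rho + n \ln d$.
\end{enumerate}

\begin{prop}
\label{p:good}
Let~$f$ be smooth and $\chi > 0$.
There is $\theta > 0$ such that for every sufficiently large~$N$ there are $K$, $\rho$ and~$C$ for which $F := f^N$ satisfies, for all~$n$,
$$ \Leb\{ x : S_n(F, x) \ge \chi N n \text{ and } \cN_n(x) < \theta n \} \le C e^{-n}. $$
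\end{prop}
\begin{proof}
Fix $\Lambda_0 \ge \max\{2, e^\chi, \sup \|Df\|\}$ and put
$$ \theta := \frac{\chi}{4 \ln\Lambda_0},
\qquad \eps := \frac{\theta\chi}{8(4d + 1) \ln\Lambda_0},
\qquad \Lambda := \Lambda_0^N,
\qquad a := \frac{\chi N}{4}. $$
Let~$A$ be given by Proposition~\ref{p:charts}, and take~$N$ so large that $A \le \theta a/2$ and $e^{a} \ge 10 e \sqrt d$.
Apply that proposition to $F$, $u_1$ and~$u_2$.
Let~$x$ be outside its exceptional set, with $S_n(F, x) \ge 4an$.

\partn{1}
By~\eqref{e:u} we have $\sum_{j < n} \ln(1/u(F^j(x))) \le 4dn \ln\Lambda$, so~\eqref{e:loss} gives $\sum e_j \le \theta a n$.
By Lemma~\ref{l:Pliss}, at most~$\theta n$ indices are not $a$-calm, and at least $2an/\ln\Lambda = 2\theta n$ indices~$k$ in~$[1, n]$ satisfy
\begin{equation}
\label{e:hyperbolic}
S_{k - j}(F, F^j(x)) \ge 2a(k - j) \quad\text{for all } j < k.
\end{equation}
It therefore suffices to show that an $a$-calm index~$k$ satisfying~\eqref{e:hyperbolic} is a good time, for suitable~$K$ and~$\rho$.

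\partn{2}
By~\eqref{e:hyperbolic}, $|D\phi_{j, k}(t_k) v| \le e^{-2a(k - j)} |D\phi_k(t_k) v|$.
So~\eqref{e:size} gives
$$ \delta|v| \le \sum_{j = 0}^k e^{a(k - j + 1) - 2a(k - j)} |D\phi_k(t_k) v| \le 2e^a |D\phi_k(t_k) v|. $$
That is, $\co(D\phi_k(t_k)) \ge 2\kappa\delta$ with $\kappa := e^{-a}/4$.
The closed ball of radius~$\kappa$ about~$t_k$ lies in~$Q$, and on it~$D\phi_k$ differs from~$D\phi_k(t_k)$ by at most~$\kappa\delta$.
Hence $|\phi_k(t) - \phi_k(t')| \ge \kappa\delta|t - t'|$ there.
It follows that for $\rho \le \kappa^2\delta$ the map~$\phi_k$ has a local inverse
$$ \psi \colon B(F^k(x), \rho) \to B(t_k, \kappa),
\quad\text{with}\quad \|D\psi\| \le (\kappa\delta)^{-1}. $$

Put $g := \phi_{0, k} \circ \psi$.
This is a right inverse of~$F^k$, hence smooth, it sends~$F^k(x)$ to~$x$, and $g_i = \phi_{k - i, k} \circ \psi$.
The function $\ln(u_l \circ \phi_{k - i, k})$ is $2^{1 - i}$-Lipschitz.
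So $\|D\ln(u_l \circ g_i)\| \le K2^{-i}$ with $K := 2/(\kappa\delta)$, and $\ln(u_l \circ g_i)$ stays within~$1$ of its value at~$F^k(x)$.
By~\eqref{e:u}, for every~$y$ in the domain of~$g$,
$$ \co(DF(g_i(y))) \ge (e\sqrt d)^{-1} \, \co(DF(F^{k - i}(x))). $$
With~\eqref{e:hyperbolic} this gives $\|Dg_i\| \le (e \sqrt d \, e^{-2a})^i \le 10^{-i}$.
Thus~$g$ is a good branch.
\end{proof}

\section{Inducing}
\label{s:inducing}
We now build Young towers whose tails are controlled by the number of good times.
Fix $F$, $K$ and~$\rho$ as in~\S\ref{s:good}.
Put $r := \rho/11$ and $B_z := B(z, 10r)$, and let~$\cG(z)$ be the set of good branches on~$B_z$.
Fix a finite set~$Z$ such that the balls~$B(z, r)$, for $z \in Z$, cover~$M$.

\begin{prop}
\label{p:inducing}
There is a subset~$Z_0$ of~$Z$, and for each $z \in Z_0$ a Young tower for~$F$ with base~$V_z$, return time~$R_z$ and measure~$\mu_z$, such that $B(z, r) \subset V_z \subset B(z, 2r)$ and the following hold.
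\begin{enumerate}
\item[1.] Almost every~$x$ with $\limsup_n \cN_n(x)/n > 0$ is in the basin of some~$\mu_z$.
\item[2.] If $z \in Z_0$, $z' \in Z$ and $B(z', r)$ meets~$\supp\mu_z$, then some $h \in \cG(z)$ satisfies $h(B_z) \subset B(z', r)$.
\item[3.] There are $C, \gamma > 0$ such that for all $z \in Z_0$ and all~$n$ and~$k$,
$$ \Leb\{ x \in V_z : R_z(x) > n \text{ and } \cN_n(x) \ge k \} \le C e^{-\gamma k}. $$
\end{enumerate}
\end{prop}

The bases come from the next lemma.
We use repeatedly that, if $g' \in \cG(z)$ and~$g'(B_z)$ meets~$B(z, 2r)$, then $g'(B_z) \subset B_z$ by~(G3), so that $g \circ g' \in \cG(z)$ for all $g \in \cG(z)$.

\begin{lemm}
\label{l:nice}
For each~$z$ there is a connected open set~$V_z$, with $B(z, r) \subset V_z \subset B(z, 2r)$, such that for $g \in \cG(z)$ the set~$g(V_z)$ is contained in~$V_z$ or disjoint from it.
\end{lemm}
\begin{proof}
Put $B := B(z, r)$.
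Let~$U_n$ be the union of the sets~$g(B)$ with $g \in \cG(z)$ of order at most~$n$, and let~$V^n$ be the component of $B \cup U_n$ containing~$B$.
We show by induction that $V^n \subset B(z, 2r)$, starting from $V^0 = B$.

Let~$Y$ be a component of~$U_n$, and let~$g$ have the least order~$m$ among the branches with $g(B) \subset Y$.
By~(G1), $F^m(Y)$ is a connected subset of $B \cup U_{n - 1}$ containing~$B$, so it lies in~$B(z, 2r)$.
The set $g(B(z, 2r))$ is open and closed in $F^{-m}(B(z, 2r))$, so it contains~$Y$.
Hence $\diam Y \le 4r/10$.
As~$V^n$ is the union of~$B$ and the components~$Y$ that meet~$B$, the induction is complete.

The set $V_z := \bigcup_n V^n$ is a component of $B \cup \bigcup_n U_n$, and it is the union of~$B$ and some sets~$g'(B)$.
So for $g \in \cG(z)$, the set~$g(V_z)$ is a connected subset of $\bigcup_n U_n$.
The lemma follows.
\end{proof}

Call~$n$ a \emph{visit} of~$x$ to~$V_z$ if $x \in g(V_z)$ for some $g \in \cG(z)$ of order~$n$.
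A good time~$n$ with $F^n(x) \in B(z, r)$ is a visit.
Suppose that $g(V_z)$ meets~$g'(V_z)$, where~$g$ and~$g'$ have orders $n < n'$.
Then $g'' := F^n \circ g'$ maps~$V_z$ into itself by Lemma~\ref{l:nice}, and $g' = g \circ g''$ by~(G2).
So the sets~$g(V_z)$ are nested or disjoint.
Moreover, the visits of~$x$ after a visit~$n$ are exactly the visits of~$F^n(x)$, shifted by~$n$.

Call~$g(V_z)$ a \emph{$k$-cylinder} if the order of~$g$ is the $k$-th visit of its points.
The $k$-cylinders are pairwise disjoint and have diameter at most $4r \cdot 10^{-k}$.
The $(k + p)$-cylinders inside a $k$-cylinder~$g(V_z)$ are the sets~$g(W)$, with~$W$ a $p$-cylinder in~$V_z$.

\begin{proof}[Proof of Proposition~\ref{p:inducing}]
Let~$A_z$ be the set of points whose visits to~$V_z$ have positive upper density, and put $Z_0 := \{ z \in Z : \Leb(A_z) > 0 \}$.

\partn{1}
Let $z \in Z_0$, and let~$R_z$ be the first visit to~$V_z$.
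If~$R_z$ were undefined on a subset of~$V_z$ of positive measure, then by~(G3) a definite proportion of each cylinder would have no further visit, and~$A_z$ would be null.
So the $1$-cylinders in~$V_z$ cover almost all of it.
By~(G3), the map $T := F^{R_z}$ has all the properties of a tower, except perhaps the integrability of~$R_z$.
These properties suffice for the existence of the ergodic measure~$\nu_T$ in Fact~\ref{f:Young}.
The set $A_z \cap V_z$ has positive measure, and on it the Birkhoff averages of~$R_z$ under~$T$ have a finite lower limit.
Hence~$R_z$ is integrable.

Almost every point of~$V_z$ is in the basin of~$\mu_z$, and therefore so is almost every point of~$A_z$.
Every~$x$ as in item~1 belongs to some~$A_z$, so item~1 follows.

\partn{2}
By~(G1), $\mu_z$-almost every point has infinitely many visits to~$V_z$.
Choose such a point in~$B(z', r)$.
The branch of a sufficiently late visit satisfies item~2.

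\partn{3}
Let $z$, $z'$ and~$h$ be as in item~2, and put $U := h(V_z) \subset V_{z'}$.
Let~$X_k$ be the set of points with at least~$k$ visits to~$V_{z'}$, of which the first~$k$ land outside~$U$.
We claim that~$\Leb(X_k)$ decays exponentially.

Here cylinders refer to~$V_{z'}$.
Take a ball~$U'$ with closure in~$U$, and~$p$ such that every $p$-cylinder meeting~$U'$ lies in~$U$.
Let~$Y_k$ be the union of the $k$-cylinders that meet~$X_k$, so that $X_k \subset Y_k$ and $Y_{k + p} \subset Y_k$.
If~$g(V_{z'})$ is a $k$-cylinder and a $(k + p)$-cylinder~$g(W)$ meets~$X_{k + p}$, then $W \not\subset U$, so~$W$ misses~$U'$.
Thus~$Y_{k + p}$ misses~$g(U')$, which by~(G3) occupies a definite proportion of~$g(V_{z'})$.
This proves the claim.

Fix one branch~$h$ for each~$z'$ as in item~2, and let~$\ell$ bound their orders.
If a visit~$m$ of~$x$ to~$V_{z'}$ lands in~$U$, then composing with~$h$ gives a visit of~$x$ to~$V_z$ no later than $m + \ell$.
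Now let $x \in V_z$ have $R_z(x) > n$ and $\cN_n(x) \ge k > \ell$.
Its orbit stays in~$\supp\mu_z$.
So for one of these~$z'$ it has at least $k' := \lceil (k - \ell)/\# Z \rceil$ visits to~$V_{z'}$ up to time $n - \ell$, and none of them lands in~$U$.
Hence $x \in X_{k'}$, and item~3 follows from the claim.
\end{proof}

\section{Exponential tails}
\label{s:main}
Here we prove the Main Theorem and Corollary~\ref{c:periodic}.
We use the following standard observation twice.
If~$\nu'$ is an ergodic measure of~$F^k$ with uniformly expanding support, then $\nu := \frac1k \sum_{j < k} F^j_*\nu'$ is an ergodic measure of~$F$ with uniformly expanding support, and
\begin{equation}
\label{e:spread}
k P_\nu(F) = P_{\nu'}(F^k),
\qquad
k \chi_\nu(F) = \int S_k(F, \cdot) \dd\nu' \le \chi_{\nu'}(F^k).
\end{equation}
In particular, condition~3 for~$(N, c)$ implies condition~3 for~$(kN, kc)$.

\begin{proof}[Proof of the Main Theorem]
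The last assertion follows from condition~1, by Fact~\ref{f:Young} and Lemma~\ref{l:tower}.
We prove $3 \Rightarrow 1$ in parts~1 and~2, then $1 \Rightarrow 2$ in part~3, and $2 \Rightarrow 3$ in part~4.

\partn{1}
Assume condition~3.
For a small $\chi > 0$ there are arbitrarily large~$N$ such that $F := f^N$ satisfies condition~3 with $c = 2\chi N$, and $\chi_\mu(F) > \chi N > \ln d$.
Fix such an~$N$ to which Proposition~\ref{p:good} applies, and let~$X_n$ be the set estimated there.
Choose an ergodic component~$\mu_0$ of~$\mu$ for~$F$ with $\chi_{\mu_0}(F) > \chi N$.
Note that $\mu_0 \le N\mu$.
By Birkhoff's theorem and the Borel--Cantelli lemma, $\mu_0$-almost every~$x$ satisfies
\begin{equation}
\label{e:eventually}
\cN_n(x) \ge \theta n \quad\text{for all large } n.
\end{equation}
By Proposition~\ref{p:inducing}(1), $\mu_0 = \mu_z$ for some $z \in Z_0$.
Viewed as a tower for~$f$, the tower over~$V_z$ gives~$\mu$, and~\eqref{e:eventually} holds Lebesgue almost everywhere on~$V_z$.
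By Proposition~\ref{p:inducing}(3), it suffices to show that $\Leb\{ x \in V_z : \cN_n(x) < \theta n \}$ decays exponentially.

Let~$x$ be in this set and satisfy~\eqref{e:eventually}.
Let~$m$ be the least integer larger than~$n$ with $\cN_m(x) \ge \theta m$.
Then $\cN_{m - 1}(x) < \theta(m - 1)$, so~$m$ is a good time of~$x$.
Hence~$x$ belongs to~$X_{m - 1}$ or to
$$ Y_m := \{ x \in V_z : m \text{ is a good time of } x \text{ and } S_m(F, x) \le \chi N m + \ln\Lambda \}. $$
Since $\Leb(X_{m - 1}) \le Ce^{-m}$, it remains to prove that~$\Leb(Y_m)$ decays exponentially.

\partn{2}
In this part constants do not depend on~$m$.
Suppose $\Leb(Y_m) > 0$.
Choose $z' \in Z$ such that $Y' := Y_m \cap F^{-m}(B(z', r))$ has measure at least $\Leb(Y_m)/\# Z$.
The ball~$B(z', r)$ meets~$\supp\mu_z$.
Let~$h$ be the branch given by Proposition~\ref{p:inducing}(2), and let~$\ell$ be its order.

The set~$Y'$ is covered by sets $g(B(z', r))$, with $g \in \cG(z')$ of order~$m$.
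Take finitely many distinct such branches $g^1, \dots, g^k$, whose images of~$B(z', r)$ all meet~$Y'$ and together cover at least half of it.
Put $p_i := J(g^i \circ h)(z)$ and $\Pi := \sum_i p_i$.
By~(G3),
$$ \Leb(Y_m) \le C\Pi. $$
The maps $g^i \circ h$ are good branches of order $m + \ell$ that send~$B_z$ into~$B(z, 3r)$, with disjoint images.
Their limit set~$\Sigma$ is uniformly expanding for~$F^{m + \ell}$, which acts on it as the full shift on~$k$ symbols.
Let~$\nu'$ be the Bernoulli measure on~$\Sigma$ with weights~$p_i/\Pi$.
By~(G3),
$$ P_{\nu'}(F^{m + \ell}) \ge -\sum_i \frac{p_i}{\Pi} \ln\frac{p_i}{\Pi} + \sum_i \frac{p_i}{\Pi} \ln p_i - C = \ln\Pi - C, $$
and $S_{m + \ell}(F, \cdot) \le (\chi N + \ln d) m + C$ on~$\Sigma$.

By Proposition~\ref{p:inducing}(2) with $z' = z$, an iterate of~$F$ maps an open subset of~$V_z$ diffeomorphically onto~$B_z$.
As~$\mu$ is invariant and $\Leb|_{V_z} \le C\mu$, we get $\Sigma \subset B_z \subset \Omega(\mu)$.
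So condition~3 applies to the $F$-invariant measure~$\nu$ obtained by averaging~$\nu'$.
For large~$m$ we have $\chi_\nu(F) < 2\chi N$ by~\eqref{e:spread}, and hence $P_\nu(F) \le -2\chi N$.
Using~\eqref{e:spread} again, $\Leb(Y_m) \le C\Pi \le C e^{-2\chi N m}$.
This proves condition~1.

\partn{3}
Assume condition~1, and let $\Lambda \ge \max\{ \lambda, C_0, \sup\|Df\| \}$.
Choose a pair~$(y, j)$ with $0 \le j < R(y)$ at random, according to the normalized product of~$\nu_T$ and the counting measure.
Then $x := f^j(y)$ has law~$\mu$.
Put $\ell_1 := R(y) - j$, and $\ell_i := R(T^{i - 1}(y))$ for $i \ge 2$.
By bounded distortion there is $\beta > 0$ such that, given $\ell_1, \dots, \ell_{i - 1}$, the probability that $\ell_i > t$ is at most~$Ce^{-2\beta t}$.
So for each $\eta > 0$ there is~$\ell(\eta) \ge 1$ such that the conditional expectation of $\exp(\beta \ell_i \mathbf{1}_{\ell_i > \ell(\eta)})$ is at most~$e^{\beta\eta/2}$.
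By Markov's inequality,
\begin{equation}
\label{e:long}
\sum_{i \le m, \ \ell_i > \ell(\eta)} \ell_i \le \eta m
\end{equation}
holds outside an event of probability at most~$e^{-\beta\eta m/2}$.

Put $b := \ln\lambda/(2\ell(\frac12))$ and $\eta_1 := b/(8d\ln\Lambda)$.
Take~$N$ with $(2d\ell(\eta_1) + 2)\ln\Lambda \le bN/4$.
Let $m := nN$, and suppose~\eqref{e:long} holds for $\eta = \frac12$ and for $\eta = \eta_1$.
The least~$k$ with $\ell_1 + \dots + \ell_k \ge m$ satisfies $m/(2\ell(\frac12)) \le k \le m$.
We apply Lemma~\ref{l:regrouping} to~$f$, with $L = N$.
Here $m_1 \ge 1/C_0$, and $m_i \ge \lambda$ for $i \ge 2$, so
$$ S_n(f^N, x) \ge bm - 2\ln\Lambda - 2d\ln\Lambda \cdot (n\ell(\eta_1) + \eta_1 m) \ge bNn/2. $$
This proves condition~2.

\partn{4}
Assume condition~2 and put $F := f^N$.
Let~$\nu$ be a measure as in condition~3 with $\chi_\nu(F) < c$, and let $\eps > 0$.
Choose an open set~$U$ with $\Leb|_U \le C\mu$, and a compact set $Y \subset U \cap \supp\nu$ with $\nu(Y) > 0$ on which the Birkhoff averages of $\ln\co(DF)$ and~$\ln JF$ converge uniformly to their integrals.
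Both functions are Lipschitz near~$\supp\nu$.
So for small~$\eta$ and large~$n$, the $(n, \eta)$-Bowen ball about each $x \in Y$ lies in $U \cap \{ S_n(F, \cdot) \le cn \}$.
By uniform expansion and bounded distortion, its volume is at least $C^{-1}/JF^n(x)$.
By Katok's entropy formula~\cite{Kat80}, for small~$\eta$ and arbitrarily large~$n$ there are at least $\exp(n(h_\nu(F) - \eps))$ disjoint balls of this kind.
Thus $\exp(n(P_\nu(F) - 2\eps)) \le Ce^{-cn}$ for arbitrarily large~$n$.
As~$\eps$ is arbitrary, $P_\nu(F) \le -c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:periodic}]
Put $F := f^N$, let~$c$ be the infimum in~\eqref{e:UHP}, and let~$\nu$ be as in condition~3.
Take a recurrent point $x \in \Omega(\mu) \cap \supp\nu$ that is generic for~$\nu$.
By uniform expansion, the inverse branches of~$F^n$ along the orbit of~$x$ are defined on balls of a fixed radius and contract exponentially.
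If~$n$ is large and~$F^n(x)$ is close to~$x$, the branch has a fixed point $p \in \Omega(\mu)$.
This point is repelling for~$F$, and $|S_n(F, p) - S_n(F, x)| \le C$.
Hence $\chi_\nu(F) \ge c$, and condition~3 holds.

For the converse we argue as in~\cite{NS98}.
Let $d = 1$, and suppose correlations decay at rate~$e^{-\gamma n}$.
Let $p \in \Omega(\mu)$ be a repelling periodic point and $c > \chi_p(f)$.
If~$n$ is a large multiple of the period, then~$f^n$ maps $B(p, e^{-2cn})$ into $B(p, e^{-cn})$.
Let~$\psi$ be the tent function of height~$1$ on the first ball, and~$\varphi$ the indicator function of the second.
Their correlation at time~$n$ is $(1 - o(1)) \int \psi \dd\mu \ge C^{-1} e^{-2cn}$, while $\Lip(\psi) = e^{2cn}$.
So $4c \ge \gamma$, and therefore $\chi_p(f) \ge \gamma/4$.
\end{proof}

\section{Mixing rates and shrinking of components}
\label{s:shrinking}
We finish by proving Theorem~\ref{t:rates} and deducing Theorem~\ref{t:ESC} from it.

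\begin{proof}[Proof of Theorem~\ref{t:rates}]
Replacing~$f$ by an iterate, we may assume that the hypothesis concerns $a_n := \Leb\{ S_n(f, \cdot) \le cn \}$.
Apply Proposition~\ref{p:good} with $\chi = c$ to a high iterate $F = f^N$.
Since $S_n(F, x) \ge S_{nN}(f, x)$,
$$ \Leb\{ \cN_n < \theta n \} \le a_{nN} + Ce^{-n}. $$
This is summable, so by Proposition~\ref{p:inducing}(1) the basins of the measures~$\mu_z$ cover almost all of~$M$.
By Proposition~\ref{p:inducing}(3), there is $\gamma_0 > 0$ such that
$$ \Leb\{ x \in V_z : R_z(x) > n \} \le a_{nN} + Ce^{-\gamma_0 n}. $$
Now view these as towers for~$f$ and apply Fact~\ref{f:Young}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ESC}]
By Theorem~\ref{t:rates} and Lemma~\ref{l:tower}, it is enough to verify the hypothesis of Theorem~\ref{t:rates} with $\alpha = 1$.
Let~$\delta_0$ and~$\chi$ be as in~\eqref{e:ESC}, fix $\Lambda_0 \ge \max\{2, e^\chi, \sup\|Df\|\}$, and put
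$$ \eta := \frac{\chi}{128 \, d \ln\Lambda_0},
\qquad
\eps := \frac{\eta\chi}{8\ln\Lambda_0}. $$
Let~$A$ be given by Proposition~\ref{p:charts}.
Take $N \ge 8A/(\eta\chi)$, and put $F := f^N$, $\Lambda := \Lambda_0^N$ and $a := \chi N/4$.
Apply that proposition to~$F$, with $u_1 = u_2 = 1$, with $2\sqrt d \, \delta \le \delta_0$, and with a length~$n'$ to be chosen below.
Let~$x$ be outside the exceptional set.
Then $\sum e_j \le \eta a n'$, so at most~$\eta n'$ indices are not $a$-calm.
The constants that follow do not depend on~$x$ or~$n'$.

\partn{1}
We show that there are $k_0, k_1 \ge 1$ such that, whenever $m + k_0$ is $a$-calm and $0 \le j \le m - k_1$,
\begin{equation}
\label{e:expansion}
\co(DF^{m - j}(F^j(x))) \ge e^{a(m - j)}.
\end{equation}
For $j \le k$, the connected set~$\phi_{j, k}(Q)$ is mapped by~$F^{k - j}$ onto~$\phi_k(Q)$, whose diameter is at most~$\delta_0$.
By~\eqref{e:ESC} it has diameter at most $Ce^{-4a(k - j)}$.
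Since $t_k \in Q'$ and $\|\phi_{j, k}\|_2 \le \delta$, Taylor's formula with increments of length $\frac12 e^{-2a(k - j)}$ gives
\begin{equation}
\label{e:small}
\|D\phi_{j, k}(t_k)\| \le C e^{-2a(k - j)}.
\end{equation}

Let $k = m + k_0$ be $a$-calm, let $v \in \R^d$, and put $w_j := D\phi_{j, k}(t_k) v$.
If~$k_0$ is large, then by~\eqref{e:small} the terms of~\eqref{e:size} with $j < m$ add up to at most~$\delta|v|/2$.
The remaining ones satisfy $|w_j| \le \Lambda^{k_0} |w_m|$.
Hence $|v| \le C|w_m|$.
In particular, $v \mapsto w_j$ is an isomorphism onto the tangent space at~$F^j(x)$ for each $j \le m$.
By~\eqref{e:small} again,
$$ |w_j| \le C e^{-2a(m - j)} |w_m| = C e^{-2a(m - j)} |DF^{m - j}(F^j(x)) w_j|. $$
This gives~\eqref{e:expansion} if~$k_1$ is large.

\partn{2}
Fix an integer $L \ge \max\{ 2(k_0 + k_1), \, 16 d k_1 \ln\Lambda / a \}$.
Given $n \ge 1$, take $n' := 2nL$.
Put $r_0 := 0$.
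As long as $r_{i - 1} < nL$, let~$r_i$ be the least integer $m \ge r_{i - 1} + k_1$ such that $m + k_0$ is $a$-calm.
It exists because $nL + k_1 + k_0 + \eta n' \le n'$.

Put $\ell_i := r_i - r_{i - 1}$.
The numbers $\ell_i - k_1$ count disjoint sets of indices that are not calm, so their sum is at most~$\eta n'$.
Hence those~$\ell_i$ that exceed~$2k_1$ add up to at most $2\eta n' = 4\eta nL$.
By~\eqref{e:expansion} and Lemma~\ref{l:regrouping},
$$ S_n(F^L, x) \ge anL - 2d\ln\Lambda \cdot (2k_1 n + 4\eta nL) \ge anL/2. $$
This holds outside a set of measure at most~$Ce^{-2nL}$, as required.
\end{proof}

\end{document}
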